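# Dynamic density functional theory with hydrodynamic interactions: Derivation from the N-body dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interacting Langevin particles whose friction tensor depends on the configuration. For bounded interactions of finite range, we prove that the empirical density converges under diffusive scaling to the solution of a dynamic density functional equation. No closure is assumed. The result holds in every dimension, for every friction constant, for all times and in an explicit range of densities. The overdamped limit commutes with this limit. The exact mobility lies between those predicted by the two existing overdamped theories, and in general equals neither.

**Key words.** dynamic density functional theory, hydrodynamic interactions, hydrodynamic limit, overdamped limit, non-gradient systems, hypocoercivity.

**AMS subject classifications.** 82C22, 60K35, 82C31, 35B27.

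## 1. Introduction

### 1.1. The existing one-body theories

Colloids in a bath are commonly described by an $N$-body Kramers equation or, at high friction, by an $N$-body Smoluchowski equation. Hydrodynamic interactions enter through a friction tensor $\Gamma$ that depends on the positions. Dynamic density functional theory (DDFT) seeks to replace these equations by a closed equation for the density [1, 2]. Its usual derivations postulate a form for the correlations.

Rex and Löwen [3] apply such a closure to the Smoluchowski equation. Goddard, Pavliotis and Kalliadasis [4] apply the Enskog closure to the Kramers equation and then let the friction tend to infinity. The first procedure averages $\Gamma^{-1}$, whereas the second inverts an average of $\Gamma$. It is observed in [4] that the resulting equations differ, and the question of which describes the particles is left undecided. To decide it, one must derive the macroscopic equation without a closure.

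### 1.2. Earlier work on hydrodynamic limits

For constant friction, hydrodynamic limits go back to Varadhan [5] in the overdamped case, and to Olla and Varadhan [6] and Tremoulet [7] with inertia. These models are of gradient type: the current is essentially the divergence of the stress, and the mobility is that of a free particle.

A configuration-dependent friction destroys this structure. For lattice systems, the non-gradient method is due to Varadhan [8] and Quastel [9]. It was extended to mixing Gibbs measures in [10] and made quantitative in [11].

In the continuum, the closest work is that of Giunti, Gu, Mourrat and Nitzschner [12, 13, 14], on overdamped particles with Poisson equilibrium and block-diagonal mobility. They study the bulk diffusion matrix and the equilibrium fluctuations, and describe the nonlinear hydrodynamic limit as expected [13]. We know of no proof of that limit, even without inertia or potential forces. With inertia, the dynamics is also non-reversible and the noise does not act on the positions.

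### 1.3. A derivation without closure

We prove that the density obeys
$$\partial_t\rho=\nabla\cdot\Big(\rho\,m_\gamma(\rho)\,\nabla\frac{\delta\mathcal F}{\delta\rho}\Big),$$
where $\mathcal F$ is the equilibrium free energy and $\gamma\in(0,\infty]$ is the friction constant. The mobility $m_\gamma$ is given by a cell problem on the infinite system. It increases to its overdamped value $m_\infty$, and
$$m_-\le m_\gamma\le m_\infty\le m_+ .$$
Here $m_-$ and $m_+$ are the mobilities that the closures of [4] and [3] assign to slowly varying densities. Both outer inequalities can be strict. Without potential forces, $m_-$ becomes exact as $\gamma\to0$.

The proof uses the entropy production, as in [15], and has three steps.

First, we bound the Fisher information in the positions. The functional is that of Hérau and Villani [16, 17]. Letizia and Olla [18] used this idea in the hydrodynamic limit of an oscillator chain.

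Second, we take a two-scale limit, in the spirit of [19], of the logarithmic gradient of the $N$-body distribution. The limit is a closed form on the phase space of infinitely many particles. We characterize such forms by a continuum version of Varadhan's theorem [8]. The averaging over boxes is his, and the use of sublinearity comes from homogenization, as in [12]. We replace the sharp cutoff by a random thinning.

Third, we show that the density stays in the range where equilibrium is unique, and prove uniqueness by Carrillo's doubling of variables [20]. This needs only continuity of the mobility.

Section 2 contains the model and the results. Section 3 solves the cell problem and Section 4 derives the macroscopic equation. Section 5 compares the mobilities, and Section 6 lists open problems. Three auxiliary lemmas are proved in Appendix A.

## 2. The model and the main results

We set the mass, the thermal energy and the interaction range equal to one. A particle is a point $q=(r,p)\in\mathbb R^d\times\mathbb R^d$. We write $dq=dr\,\mathcal N(dp)$, where $\mathcal N$ is the standard Gaussian law. A configuration $\eta$ has finitely many particles in each bounded region, and configurations converge when their particles do so locally. The configuration with $q$ added is $\eta+q$, and $\tau_y$ shifts all positions by $-y$. The ball of radius $s$ about the origin is $B_s$.

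The energy $U$ and the symmetric matrix $\Gamma=(\Gamma_{ij})$, with $d\times d$ blocks, are smooth functions of the positions of a finite configuration. They are respectively invariant and covariant under relabelling and Euclidean isometries. We make two assumptions, in which $C_0$ is an arbitrary constant.

* **Assumption 1** (Potential). $U$ vanishes on configurations with at most one particle. The insertion energy $W(r,\eta)=U(\eta+q)-U(\eta)$ depends only on the particles within distance one of $r$, and
$$|W|+|\nabla_rW|^2+\sum_i|\nabla_{r_i}W|^2+\|\nabla^2U\|_{\rm op}\le C_0 .$$

* **Assumption 2** (Friction). Row $i$ of $\Gamma$ is supported on, and depends only on, the particles within distance one of $r_i$. For every vector $v$, with $k$ running over the position coordinates,
$$\Gamma\ge C_0^{-1},\qquad \sum_j|\Gamma_{ij}|\le C_0,\qquad \sum_k|(\partial_k\Gamma)v|^2\le C_0|v|^2 .$$

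The admissible activities are $z<z_*$, where
$$z_*=\frac1{4\alpha},\qquad \alpha=\sup_{\eta,q'}\int\big|e^{-W(r,\eta+q')}-e^{-W(r,\eta)}\big|\,dr .$$
If $W\ge0$, then $\alpha\le|B_1|$. If $U=0$, then $z_*=\infty$.

**Example** (Pair interactions). Take a potential $V_2\ge0$ and friction matrices $Z_1,Z_2$ as in [4], smooth, isotropic and supported in $B_{1/8}$. Let $Z^{ij}$ act on particles $i,j$ as $\begin{pmatrix}Z_1&Z_2\\Z_2&Z_1\end{pmatrix}(r_i-r_j)$, and suppose $Z^{ij}\ge0$. We saturate these interactions at an arbitrary occupation number $n_0\ge3$.

Let $w$ be a smooth radial probability density supported in $B_{1/8}$. Let $0\le\zeta\le1$ be smooth, radial, equal to one on $B_{1/4}$ and supported in $B_{1/2}$. Let $\chi$ decrease smoothly from one to zero on $[n_0,n_0+1]$. With $\chi_y=\chi(\sum_i\zeta(r_i-y))$ and $w_y^{ij}=w(\frac{r_i+r_j}2-y)$, put
$$U=\int\Big[\chi_y\sum_{i<j}w^{ij}_yV_2(r_i-r_j)+C_1(1-\chi_y)\Big]dy,\qquad \Gamma=1+\int\chi_y\sum_{i<j}w_y^{ij}Z^{ij}\,dy,$$
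where $C_1=(n_0+1)^2\|w\|_\infty\|V_2\|_\infty$. These are exactly the pairwise additive expressions unless more than $n_0$ particles lie in a ball of radius $1/2$.

Where $\chi_y\neq0$, at most $n_0+1$ particles enter the sums, and $\sum_i|\nabla\zeta|^2\le C\sum_i\zeta\le C(n_0+1)$. Both assumptions follow. The integrand of $U$ increases when a particle is added, so $z_*\ge1/(4|B_1|)$ for all $V_2$ and $n_0$.

**Dynamics.** We place $N=N_L$ particles on the torus $L\mathbb T$, where $\mathbb T=\mathbb R^d/\mathbb Z^d$ and $L\to\infty$. By locality, $U$, $\Gamma$ and their bounds carry over to this torus. Fix $V\in C^\infty(\mathbb T)$ and let $U_L=U+\sum_iV(r_i/L)$. For $\gamma<\infty$ the particles obey
$$dr=p\,d\tau,\qquad dp=-\nabla U_L\,d\tau-\gamma\Gamma p\,d\tau+\sqrt{2\gamma\Gamma}\,dB,$$
and are observed at time $\tau=\gamma L^2t$. The case $\gamma=\infty$ denotes the overdamped limit at fixed $N$ [21],
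$$dr=(-\Gamma^{-1}\nabla U_L+\operatorname{div}\Gamma^{-1})\,d\tau+\sqrt{2\Gamma^{-1}}\,dB,\qquad \tau=L^2t .$$
In that case we attach auxiliary Ornstein–Uhlenbeck momenta, which do not affect the positions.

Let $f_t$ be the density of the law with respect to the probability measure $\nu_L\propto e^{-U_L}dq_1\cdots dq_N$. With $\nabla=(\nabla_r,\nabla_p)$ and adjoints taken in $L^2(\nu_L)$,
$$\partial_tf=-L^2\nabla^*\mathcal A\nabla f,\qquad
\mathcal A(\omega,\Phi)=\begin{cases}(-\gamma\Phi,\ \gamma\omega+\gamma^2\Gamma\Phi),&\gamma<\infty,\\ (\Gamma^{-1}\omega,\ \Phi),&\gamma=\infty.\end{cases}\tag{2.1}$$
If $P_t$ is the density with respect to $dq_1\cdots dq_N$, the empirical density and the free energy per volume are
$$\pi^L_t=L^{-d}\sum_i\delta_{r_i/L},\qquad \mathcal E_L(t)=L^{-d}\,E\big[\log(N!\,P_t)+U_L\big].$$

**Equilibrium.** A random configuration is *Gibbs with intensity* $\lambda(q,\eta)$ if, for all $\varphi\ge0$,
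$$E\sum_{q\in\eta}\varphi(q,\eta-q)=E\int\varphi(q,\eta)\lambda(q,\eta)\,dq .\tag{2.2}$$
It has *activity* $z$ if $\lambda=ze^{-W}$. By Lemma 3.1, for $z<z_*$ there is exactly one such law $\mu_z$. Its density $\varrho(z)$ is strictly increasing, and we set $\rho_*=\varrho(z_*-)$. The pressure and the free energy are
$$\Pi(s)=\lim_{\ell\to\infty}\ell^{-d}\log\sum_n\frac{e^{sn}}{n!}\int_{[0,\ell]^{dn}}e^{-U},\qquad \mathfrak f(\rho)=\sup_s\,(s\rho-\Pi(s)),$$
$$\mathcal F[\rho]=\int_{\mathbb T}\big(\mathfrak f(\rho)+V\rho\big)\,dx .$$

**Mobility.** A *field* is a function $Y(q,\eta)$ invariant under joint translations. Its value at particle $i$ is $Y_i=Y(q_i,\eta-q_i)$, and its mean per particle is
$$\langle Y\rangle=\varrho(z)^{-1}E_{\mu_z}\sum_{r_i\in[0,1]^d}Y_i .$$
Let $\mathcal H_z$ be the Hilbert space of $\mathbb R^{2d}$-valued fields $Y=(Y^r,Y^p)$ with inner product $\langle X,Y\rangle=\langle X\cdot Y\rangle$. By stationarity, $(\Gamma Y)_i=\sum_j\Gamma_{ij}Y_j$ defines a symmetric operator on square-integrable $\mathbb R^d$-valued fields, with spectrum in $[C_0^{-1},C_0]$.

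A *test field* is bounded, continuous and depends only on the particles within a fixed distance of $r$. Test fields are dense in $\mathcal H_z$ and are preserved by $\Gamma$. A *test function* $F$ is bounded and depends only on the particles in a bounded region, and $\nabla_qF(\eta+q)$ is bounded and continuous. It generates the test field
$$\nabla^\sharp F(q,\eta)=\int\nabla_q\,F(\tau_y(\eta+q))\,dy .$$
Let $\mathcal P_z$ be the closure of these fields in $\mathcal H_z$. A *corrector* for $\xi\in\mathbb R^d$ is a solution of the cell problem
$$X\in(\xi,0)+\mathcal P_z,\qquad \mathcal AX\perp\mathcal P_z .\tag{2.3}$$
Lemma 3.4 shows that correctors exist and define a scalar $m_\gamma$ by
$$\langle(\mathcal AX)^r\rangle=m_\gamma\,\xi,\qquad\langle X,\mathcal AX\rangle=m_\gamma|\xi|^2 .\tag{2.4}$$
We regard $m_\gamma$ as a function of $\rho=\varrho(z)$.

The macroscopic equation is
$$\partial_t\rho=\nabla\cdot\big(\rho\,m_\gamma(\rho)\nabla(\mathfrak f'(\rho)+V)\big)=\Delta K(\rho)+\nabla\cdot(M(\rho)\nabla V),\tag{2.5}$$
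where $M=\rho m_\gamma$, $K'=M\mathfrak f''$ and $K(0)=0$. A *weak solution* is a distributional solution that lies in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for every $T$ and takes values in a compact subset of $[0,\rho_*)$.

**Theorem 2.1** (Derivation of DDFT). *Let $d\ge1$ and $\gamma\in(0,\infty]$, and let Assumptions 1 and 2 hold. Let $\rho_0\not\equiv0$ satisfy*
$$0\le\rho_0\le\rho^+:=\varrho(e^{s_0-V})$$
*for some $s_0$ with $e^{s_0-\min V}<z_*$. Suppose that $\pi_0^L\to\rho_0$ weakly in probability and that $\limsup\mathcal E_L(0)\le\mathcal F[\rho_0]$. Then (2.5) has a unique weak solution $\rho$ starting from $\rho_0$. For every $t\ge0$, $\pi_t^L\to\rho_t$ weakly in probability.*

The condition on $\mathcal E_L(0)$ is the usual local equilibrium condition. It holds for local Gibbs states with continuous positive profile, conditioned on their most likely particle number. If $U=0$, every bounded nonzero profile is admissible.

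For a unit vector $e$, regarded as a constant field, put
$$m_-=\langle e,\Gamma e\rangle^{-1},\qquad m_+=\langle e,\Gamma^{-1}e\rangle .$$

**Theorem 2.2** (The exact mobility). *Let $0<\rho<\rho_*$.*

1. *$m_\gamma$ is nondecreasing in $\gamma$, and $m_-\le m_\gamma\le m_\infty\le m_+$. Moreover,*
$$m_\infty=\inf_F\big\langle e+\nabla_r^\sharp F,\ \Gamma^{-1}(e+\nabla_r^\sharp F)\big\rangle,\tag{2.6}$$
*where $F$ runs over test functions of the positions.*
2. *As $\gamma\to\infty$, $m_\gamma\to m_\infty$. The solutions in Theorem 2.1 converge in $L^2((0,T)\times\mathbb T)$ to the solution for $\gamma=\infty$. Thus the overdamped and hydrodynamic limits commute.*
3. *If $U=0$, then $m_\gamma\to m_-$ as $\gamma\to0$.*
4. *In the Example, if $Z_1+Z_2\not\equiv0$, then $m_-<m_\gamma$ for every $\gamma\in(0,\infty]$. If $V_2=0$, $Z_2=0$ and $Z_1\not\equiv0$ is scalar, then also $m_\infty<m_+$.*

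## 3. The cell problem

### 3.1. Properties of the equilibrium

**Lemma 3.1.** *Let $0<z<z_*$.*

1. *For a finite configuration $\sigma$ and a function $0\le\theta\le1$, there is exactly one Gibbs law with intensity $\lambda=z\theta(r)e^{-W(r,\sigma+\eta)}$. For bounded local $F$ it satisfies*
$$\operatorname{Var}F\le\tfrac43E\int|F(\eta+q)-F(\eta)|^2\lambda\,dq .$$
*The law $\mu_z$ is stationary, isotropic, ergodic and weakly continuous in $z$.*
2. *We have $\mathfrak f'(\varrho(z))=\log z$ and $3\alpha\varrho(z)<1$. On $(0,\rho_*)$, $\mathfrak f'$ is locally Lipschitz with $\frac34\le\rho\mathfrak f''\le\frac54$. A stationary Gibbs law of activity at least $z_*$ has density at least $\rho_*$.*
3. *Let $3\alpha\rho_1<1$. Condition $\mu_z$ on the exterior of a cube $\Lambda$ and on the number of particles in $\Lambda$. If at most $\rho_1|\Lambda|$ particles lie within distance one of $\Lambda$, then*
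$$\operatorname{Var}u\le C(\rho_1)\sum_iE\operatorname{Var}_iu,$$
*where $\operatorname{Var}_i$ is the variance in $q_i$ given the other particles.*
4. *If $\pi^L$ converges in law to $\pi$, then $E\mathcal F[\pi]\le\liminf\mathcal E_L$. Here $\mathcal F=\infty$ on measures without a density.*

*Proof.* See Appendix A.1. ∎

### 3.2. Control of the position gradient

In this subsection $\gamma<\infty$ and we use the microscopic time $\tau$. Equation (2.1) reads $\partial_\tau f=\mathcal Lf$, with
$$\mathcal L=-p\cdot\nabla_r+\nabla U_L\cdot\nabla_p-\gamma\nabla_p^*\Gamma\nabla_p .$$
We treat two cases together.

* In the *entropic case*, $(\omega,\Phi)=\nabla\log f$ and norms are in $L^2(f\nu_L)$. The initial density is smooth, bounded above and below, and has bounded derivatives.
* In the *linear case*, $(\omega,\Phi)=\nabla u$ and norms are in $L^2(\nu_L)$. Here $\partial_\tau u=\mathcal Lu$ on the covering space and $u(0)=\sum_ie\cdot r_i$, so that $\nabla u$ is periodic.

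At fixed $N$, differentiating the stochastic flow shows that all derivatives of $f$ and $u$ grow at most exponentially in $p$, locally uniformly in time. This justifies the integrations by parts below.

Let $a=\|\Phi\|$, $b=\|\omega\|$, $c=(\Phi,\omega)$ and $\kappa=\sup\|\nabla^2U_L\|_{\rm op}$. Let
$$a_2^2=\sum_k(\nabla_p\Phi_k,\Gamma\nabla_p\Phi_k),\qquad b_2^2=\sum_k(\nabla_p\omega_k,\Gamma\nabla_p\omega_k).$$

**Lemma 3.2.** *With $C$ independent of $N$, $L$ and $\gamma$,*
$$\begin{aligned}(a^2)'&\le-2\gamma a_2^2+2ab,\\ (b^2)'&\le-\gamma b_2^2+2\kappa ab+C\gamma a^2,\\ c'&\le-\tfrac12b^2+2\gamma a_2b_2+C\gamma aa_2+(C\gamma^2+\kappa)a^2 .\end{aligned}\tag{3.1}$$
*Consequently $\int_1^Tb^2\,d\tau\le C_\gamma\int_0^Ta^2\,d\tau$, uniformly in $N$, $L$ and $T$.*

*Proof.* For coordinate derivatives $\partial,\partial'$ and $h=\log f$, the chain rule for $\mathcal L$ gives
$$\frac d{d\tau}\int f\,\partial h\,\partial'h\,d\nu_L=\int\Big(-2\gamma f\,\nabla_p\partial h\cdot\Gamma\nabla_p\partial'h+[\partial,\mathcal L]f\,\partial'h+[\partial',\mathcal L]f\,\partial h\Big)d\nu_L .$$
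The commutators are
$$[\partial_{p_k},\mathcal L]=-\partial_{r_k}-\gamma(\Gamma\nabla_p)_k,\qquad[\partial_{r_k},\mathcal L]=(\nabla^2U_L\nabla_p)_k-\gamma\nabla_p^*(\partial_k\Gamma)\nabla_p .$$
Therefore
$$\begin{aligned}\tfrac12(a^2)'&=-\gamma a_2^2-c-\gamma(\Phi,\Gamma\Phi),\\ \tfrac12(b^2)'&=-\gamma b_2^2+(\nabla^2U_L\Phi,\omega)-\gamma\textstyle\sum_k(\partial_k\Gamma\,\Phi,\nabla_p\omega_k),\\ c'&=-b^2-\gamma(\Gamma\Phi,\omega)+(\nabla^2U_L\Phi,\Phi)-\gamma\textstyle\sum_k(2\Gamma\nabla_p\omega_k+\partial_k\Gamma\,\Phi,\nabla_p\Phi_k).\end{aligned}$$
The same commutators give the same identities in the linear case. Assumption 2 and Young's inequality yield (3.1).

Put $w=\min(\tau,1)$ and $G=100wa^2+w^2c+w^3b^2/50$. Then $G\ge0$ and $G(0)=0$. Since $2w^2a_2b_2\le50wa_2^2+w^3b_2^2/50$, (3.1) gives
$$G'\le-150\gamma wa_2^2-\tfrac{11}{25}w^2b^2+C_\gamma(a^2+wab+waa_2)\le-\tfrac14w^2b^2+C_\gamma a^2 .$$
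Integrating in time proves the last claim. ∎

### 3.3. Closed fields

A field $X=(\omega,\Phi)\in\mathcal H_z$ is *closed* if, for $\mu_z$-almost every $\eta$, the vector field
$$(q,q')\mapsto\big(X(q,\eta+q'),\,X(q',\eta+q)\big)$$
is curl-free on $\mathbb R^{4d}$ in the sense of distributions. By (2.2) and Fubini's theorem, $(X_i)$ is then curl-free in any finite number of particles. The *tilt* of $X$ is
$$\xi(X)=E_{\mu_z}\int\omega((0,p),\eta)\,\mathcal N(dp)=z^{-1}\varrho(z)\langle\omega e^W\rangle .$$
Elements of $\mathcal P_z$ are closed and have tilt zero.

Closedness can be expressed through test fields that do not depend on $z$. Let $\beta\in C_c^\infty(\mathbb R^{4d};\mathbb R^{4d})$ be divergence-free. Let $g$ be bounded, continuous and local, and let it vanish when too many particles lie near the support of $\beta$. With $\eta^{ij}=\eta-q_i-q_j$, define a test field $Y$ by requiring, for all finitely supported $v$, that
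$$\sum_iv_i\cdot Y_i=\int\sum_{i\ne j}(v_i,v_j)\cdot\beta(\tau_yq_i,\tau_yq_j)\,g(\tau_y\eta^{ij})\,e^{U(\eta)-U(\eta^{ij})+(|p_i|^2+|p_j|^2)/2}\,dy .\tag{3.2}$$
Two applications of (2.2) cancel the exponential. Hence $X$ is closed if and only if $\langle X,Y\rangle=0$ for a suitable countable family of these fields.

**Proposition 3.3.** *If $0<z<z_*$ and $X\in\mathcal H_z$ is closed, then $X\in(\xi(X),0)+\mathcal P_z$.*

*Proof.* We may assume that $\xi(X)=0$. We shall construct local functions whose gradients approximate $X$.

*Step 1: Admissible functions.* Let $Y(q,\eta)$, not necessarily translation invariant, vanish for $r$ outside a ball $B$. Stationarity and the Cauchy–Schwarz inequality give
$$\Big\|\int Y(\tau_y\cdot,\tau_y\cdot)\,dy\Big\|_{\mathcal H_z}^2\le C|B|\;E\sum_i|Y_i|^2 .\tag{3.3}$$
It follows that $\nabla^\sharp F\in\mathcal P_z$ whenever $F\in L^2(\mu_z)$ is local, $q\mapsto F(\eta+q)$ is in $H^1_{\rm loc}$, and $E\sum_i|\nabla_iF|^2<\infty$.

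Indeed, truncate $F$ and smooth it in each particle, by convolution in $r$ and by the Mehler kernel in $p$. Then multiply by a smooth cutoff in the number of particles in a larger ball. On the support of that cutoff, the local law under $\mu_z$ is comparable to a Poisson law. The resulting test functions therefore approximate $F$ in the seminorm on the right of (3.3).

Locally, every $\mu_z$ is dominated by a multiple of a Poisson law of integer intensity. Thus one countable family of test functions generates all the spaces $\mathcal P_z$.

*Step 2: A small primitive.* Let $\Lambda=(-3\ell,3\ell)^d$ with $\ell$ a large integer. Choose $\rho_1>\varrho(z)$ with $3\alpha\rho_1<1$. Let $G$ be the event that at most $\rho_1|\Lambda|$ particles lie within distance one of $\Lambda$. By ergodicity, $\mu_z(G)\to1$.

Fix the exterior of $\Lambda$ and the number $n$ of particles inside. The domain $(\Lambda\times\mathbb R^d)^n$ is convex, so $1_GX$ has a unique primitive $u\in H^1$ with conditional mean zero. By uniqueness, $u$ is symmetric. We claim that
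$$Eu^2=o(\ell^{d+2}).\tag{3.4}$$
Let $\chi(\cdot,\eta)$ be a primitive of $q\mapsto X(q,\eta)$, and let $\bar\chi$ be its average over $p$. Lemma 3.1(3), identity (2.2) and the Gaussian Poincaré inequality give
$$Eu^2\le CE\inf_c\int_{\Lambda\times\mathbb R^d}|\chi-c|^2dq\le C\ell^d+CE\inf_c\int_\Lambda|\bar\chi-c|^2dr .$$
The random function $\nabla\bar\chi$ is stationary and square-integrable, with mean $\xi(X)=0$. By the mean ergodic theorem and the compactness of $L^2\subset H^{-1}$, $(\nabla\bar\chi)(\ell\,\cdot)$ tends to zero in $L^2(\mu_z;H^{-1}((-3,3)^d))$. Nečas's inequality on that cube, $\inf_c\|h-c\|_{L^2}\le C\|\nabla h\|_{H^{-1}}$, now gives (3.4).

*Step 3: Localization by thinning.* Let $\theta$ decrease smoothly from one to zero on $[0,1]$. Since $\theta$ and $1-\theta$ are nonnegative with bounded second derivatives, $|\theta'|^2\le C\theta(1-\theta)$. For integers $\ell\le k<2\ell$, set $\theta_k(r)=\theta(|r|-k)$.

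Retain each particle independently with probability $\theta_k(r_i)$. Let $\epsilon_i$ be the indicator of retention and $\sigma$ the retained configuration. Define
$$u_k(\sigma)=E[u\mid\sigma],\qquad F_k(\eta)=E[u_k(\sigma)\mid\eta],\qquad v_k=E[u\mid\eta\text{ in }B_k].$$
The function $F_k$ is local. By (2.2), the discarded particles are, given $\sigma$, Gibbs with intensity $z(1-\theta_k)e^{-W(r,\sigma+\cdot)}$. Moreover,
$$u_k(\sigma+q)=\frac{E[u(\eta+q)e^{-W(r,\eta)}\mid\sigma]}{E[e^{-W(r,\eta)}\mid\sigma]},$$
$$F_k(\eta+q)=\theta_k(r)\,E[u_k(\sigma+q)\mid\eta]+(1-\theta_k(r))F_k(\eta).$$
Thus $q\mapsto F_k(\eta+q)$ is in $H^1_{\rm loc}$. Differentiating, we find $\nabla_iF_k=A_i^k-R_i^k+S_i^k$, where
$$A_i^k=E\big[\epsilon_iE[1_GX_i\mid\sigma]\,\big|\,\eta\big],\qquad R^k_i=E\big[\epsilon_i\operatorname{Cov}(u,\nabla_iU\mid\sigma)\,\big|\,\eta\big],$$
$$S_i^k=\frac{\nabla\theta_k}{\theta_k(1-\theta_k)}(r_i)\,\operatorname{Cov}(u_k,\epsilon_i\mid\eta).$$
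We set $S_i^k=0$ where $\theta_k(r_i)\in\{0,1\}$.

*Step 4: The boundary terms.* Given $\eta$, the $\epsilon_i$ are independent. Bessel's inequality therefore gives $\sum_i|S_i^k|^2\le C\operatorname{Var}(u_k\mid\eta)$. The function $v_k$ is determined by $\sigma$ and also by $\eta$, and $u_k=E[v_{k+1}\mid\sigma]$. Hence
$$E\sum_i|S_i^k|^2\le CE(v_{k+1}-v_k)^2 .$$
For vectors $h_i$ attached to the retained particles, Lemma 3.1(1) and Assumption 1 give
$$\operatorname{Var}\Big(\sum_ih_i\cdot\nabla_iU\,\Big|\,\sigma\Big)\le C\sup_\eta\int\Big|\sum_ih_i\cdot\nabla_iW(r,\eta)\Big|^2dr\le C\sum_i|h_i|^2 .$$
These forces depend only on the particles in $B_{k+2}$, so $u$ may be replaced by $v_{k+2}-v_k$ in $R_i^k$. By duality,
$$E\sum_i|R_i^k|^2\le CE(v_{k+2}-v_k)^2 .$$
Both $R_i^k$ and $S_i^k$ vanish unless $\big||r_i|-k\big|\le1$. Since $(v_k)$ is a martingale, (3.4) yields
$$E\sum_i\Big|\frac1\ell\sum_k(S_i^k-R_i^k)\Big|^2\le\frac C{\ell^2}Eu^2=o(\ell^d).$$

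*Step 5: The main term.* The map $Y\mapsto E[\epsilon_iE[Y_i\mid\sigma]\mid\eta]$ does not increase $E\sum_{r_i\in\Lambda}|Y_i|^2$. For a test field $Y$, it returns $\theta_k(r_i)Y_i$ outside a shell of bounded width. Approximating $X$ by test fields and using $\mu_z(G)\to1$, we obtain
$$E\sum_i|A_i^k-\theta_k(r_i)X_i|^2=o(\ell^d),$$
uniformly in $k$.

Put $F=\ell^{-1}\sum_kF_k$ and $\bar\theta=\ell^{-1}\sum_k\theta_k$. We have shown that $E\sum_i|\nabla_iF-\bar\theta(r_i)X_i|^2=o(\ell^d)$. Since $\int\bar\theta\ge c\ell^d$, (3.3) shows that $\nabla^\sharp F/\int\bar\theta\to X$ in $\mathcal H_z$. ∎

### 3.4. Existence of correctors

We use the following consequence of the Riesz representation theorem. Suppose that finite measures $\mathsf C_n$ on a Polish space converge weakly to $\mathsf C$, and that $X_n$ is bounded in $L^2(\mathsf C_n)$. Along a subsequence there is $X\in L^2(\mathsf C)$ such that
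$$\int X_n\varphi\,d\mathsf C_n\to\int X\varphi\,d\mathsf C$$
for bounded continuous $\varphi$, and $\|X\|\le\liminf\|X_n\|$. We call $X$ the *weak limit*.

**Lemma 3.4.** *Correctors exist, (2.4) holds, and $m_\gamma$ is continuous on $(0,\rho_*)$. For $\xi=e$ and $\gamma<\infty$, the corrector $X=(\omega,\Phi)$ can be chosen with $\|\Phi\|\le C/\gamma$ and $\|\omega\|\le C_\gamma$. One may take $C_\gamma=C$ for $\gamma\ge1$, and $C_\gamma=C\gamma^{-2/3}$ if $U=0$ and $\gamma\le1$.*

*Proof.* For $\gamma=\infty$, existence follows from the Lax–Milgram theorem. Let $\gamma<\infty$ and consider the linear case of Section 3.2 with $V=0$. The periodic function $v=u-u(0)$ solves $\partial_\tau v=\mathcal Lv-\sum_ie\cdot p_i$. Thus
$$\tfrac12(\|v\|^2)'=-\gamma(\Phi,\Gamma\Phi)-(e,\Phi)\le-\frac\gamma{2C_0}a^2+\frac{CN}\gamma .$$
It follows that $\|v(T)\|^2\le CNT/\gamma$ and $\int_0^Ta^2\le CNT/\gamma^2$. By Lemma 3.2, $\int_1^Tb^2\le C_\gamma NT$. We can therefore choose times $T_n\to\infty$ at which $a^2+b^2$ stays bounded.

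Average (3.1) over $[0,T_n]$ and pass to a subsequence. Denoting the limiting root mean squares by the same letters, we get
$$\gamma a_2^2\le ab,\qquad\gamma b_2^2\le2\kappa ab+C\gamma a^2,\qquad b^2\le C\big(\gamma a_2b_2+\gamma aa_2+(\gamma^2+\kappa)a^2\big).$$
For $\gamma\ge1$, these imply $b^2\le C(ab+\gamma^2a^2)$, and so $b\le C\gamma a$. For $\kappa=0$ and $\gamma\le1$, they imply $b^2\le C\gamma^{1/2}a^{3/2}b^{1/2}+C\gamma^2a^2$, and so $b\le C\gamma^{1/3}a$.

Let $X^{L,N}$ be a weak limit in $L^2(\nu_L)$ of the time averages of $\nabla u$. It obeys the stated bounds multiplied by $\sqrt N$. It is orthogonal to the fields (3.2), and its position component satisfies $\int_{L\mathbb T}\omega(q,\eta)\,dr=L^de$. For $F$ bounded with bounded gradient,
$$\int_0^T(\mathcal A\nabla u,\nabla F)\,d\tau=-\gamma(v(T),F)=O(\sqrt T),$$
so $(\mathcal AX^{L,N},\nabla F)=0$.

Now choose $N$ with the grand canonical weights of activity $z$, and let $L\to\infty$. The local laws converge to $\mu_z$, because their limit points satisfy (2.2). Let $X$ be a weak limit of $X^{L,N}$. The relations above involve only test fields and pass to the limit. Thus $X$ is closed, has tilt $e$, and satisfies $\mathcal AX\perp\mathcal P_z$. By Proposition 3.3, it is a corrector.

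The difference $D$ of two correctors satisfies $\langle D,\mathcal AD\rangle=0$, so $(\mathcal AX)^r$ is unique. Its mean is linear in $\xi$ and commutes with $O(d)$, and is therefore a scalar multiple of $\xi$. Testing (2.3) with $X-(\xi,0)$ gives the second identity in (2.4).

Finally, let $z_n\to z$. By the same argument, any weak limit of bounded correctors at $z_n$ is a corrector at $z$. This proves continuity. When $\gamma=\infty$, we use here that $\Gamma^{-1}$ is a limit in operator norm of polynomials in $\Gamma$, uniformly in $z$. ∎

## 4. The macroscopic equation

We now prove Theorem 2.1. We use the bounds $C_0^{-1}\le m_\gamma\le C_0$ from Theorem 2.2(1), whose proof relies only on Section 3. With Lemmas 3.1 and 3.4, they show that $K$ is bi-Lipschitz and $M$ is continuous on $[0,\rho_*)$.

### 4.1. Compactness

We may assume that $f_0$ is symmetric and as regular as in Section 3.2. Indeed, such densities approximate any symmetric one in entropy and total variation, and the dynamics contracts total variation. Fix $T>0$ and put
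$$X^L=L\nabla\log f_t .$$
By (2.1),
$$\mathcal E_L(t)+L^{-d}\int_0^tE[X^L\cdot\mathcal AX^L]\,ds=\mathcal E_L(0).\tag{4.1}$$
Since $|U|\le C_0N$, $\mathcal E_L$ is bounded below. Together with Lemma 3.2, this gives
$$L^{-d}\int_{t_L}^TE\sum_i|X_i^L|^2\,dt\le C,\qquad t_L=\frac1{\gamma L^2}.\tag{4.2}$$
The component $(\mathcal AX^L)^r$ is controlled on all of $[0,T]$ by (4.1). The interval $[0,t_L]$ thus makes a vanishing contribution to the current, and we set $X^L=0$ there when taking weak limits.

Call $\Psi(\pi)$ a *cylinder function* if it is a smooth function of finitely many integrals of smooth functions. For such $\Psi$,
$$\frac d{dt}E\Psi(\pi^L_t)=-L^{-d}E\sum_i\nabla\frac{\delta\Psi}{\delta\pi}(r_i/L)\cdot(\mathcal AX^L)_i^r .\tag{4.3}$$
The right side is bounded in $L^2(0,T)$. Along a subsequence, the law of $\pi_t^L$ therefore converges for every $t$ to a law $Q_t$, with $Q_0=\delta_{\rho_0}$. By Lemma 3.1(4), $Q_t$ is carried by densities $\rho$. We write $\mathbf E$ for expectations in the limit.

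Consider the empirical field and the measure seen from a particle,
$$R^L=\int_{\mathbb T}\delta_{(x,\tau_{Lx}\eta)}\,dx,\qquad \mathsf C_L=L^{-d}\int_0^TE\sum_i\delta_{(t,\ \pi_t^L,\ r_i/L,\ p_i,\ \tau_{r_i}(\eta-q_i))}\,dt .$$
The entropy relative to a Poisson process is $O(L^d)$. By the entropy inequality, so are $E\sum_i|p_i|^2$ and $E\sum n\log n$, where $n$ runs over the occupation numbers of unit cells. Local particle numbers are thus uniformly integrable, and both $\mathsf C_L$ and the laws of $R^L$ are tight.

Pass to a subsequence along which $\mathsf C_L\to\mathsf C$. Let $X=(\omega,\Phi)$ and $J$ be weak limits of $X^L=(\omega^L,\Phi^L)$ and $(\mathcal AX^L)^r$. Below, "almost everywhere" refers to $dt\,Q_t(d\rho)\,dx$. The *fluid set* is the set of $(t,\rho,x)$ with $0<\rho(x)<\rho_*$.

### 4.2. Local equilibrium

**Lemma 4.1.** *The $(t,\rho,x)$-marginal of $\mathsf C$ is $\rho(x)\,dt\,Q_t(d\rho)\,dx$. There is a function $z(t,\rho,x)$ with the following properties.*

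1. *$e^{-C_0}z\le\rho\le e^{C_0}z$. Also, $\rho<\rho_*$ if and only if $z<z_*$, and then $\rho=\varrho(z)$.*
2. *$\int_0^T\mathbf E\int|\nabla\sqrt z|^2\,dx\,dt<\infty$.*
3. *Almost everywhere on the fluid set, the conditional mean under $\mathsf C$ given $(t,\rho,x)$ is the mean $\langle\cdot\rangle$ at activity $z$, and $\xi(X)=\nabla(\log z+V)$.*

*Proof.* Let $\eta'=\eta-q_1$. Write $N$ times the conditional density of $q_1$ given $\eta'$ as $z_L(q,\eta')e^{-W(r,\eta')}$. By symmetry,
$$E\sum_i\varphi(q_i,\eta-q_i)=E\int\varphi(q,\eta')\,z_L(q,\eta')\,e^{-W(r,\eta')}dq,\tag{4.4}$$
and $L\nabla_q\log z_L=X_1^L-(\nabla V,0)$.

Let $\bar z_L(x)$ be the average of $z_L((Lx,p),\eta')$ over $p$. Normalization gives $\int\bar z_L\,dx\le C$. From (4.2), convexity of the Fisher information and the Gaussian Poincaré inequality, we get
$$\int_{t_L}^TE\int|\nabla\sqrt{\bar z_L}|^2dx\,dt\le C,\qquad\int_{t_L}^TE\iint|z_L-\bar z_L|\,\mathcal N(dp)\,dx\,dt\le\frac CL .$$
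Take $t$ uniformly distributed. By Rellich's theorem, the laws of $\bar z_L$ are tight in $L^1(\mathbb T)$. Let $(t,\rho,R,\bar z)$ be a limit in law of $(t,\pi^L,R^L,\bar z_L)$, and disintegrate $R=dx\,R_x$. Almost every $R_x$ is stationary. By uniform integrability, it has density $\rho(x)$, and $\mathsf C$ is obtained by viewing $R_x$ from a particle and averaging.

Let $\varphi$ be bounded, continuous, local and compactly supported in $r$. Let $\psi$ be a smooth function of $t$, $x$ and finitely many integrals of bounded continuous local functions against $\pi$ and $R$. Apply (4.4) to
$$\int\psi(t,\pi^L,R^L,x)\,\varphi(\tau_{Lx}q,\tau_{Lx}\eta')\,dx,$$
with $\pi^L$ and $R^L$ computed from $\eta'$. Removing one particle changes $\psi$ by $O(L^{-d})$. In the limit,
$$\mathbf E\int\psi\;E_{R_x}\Big[\sum_{q\in\eta}\varphi(q,\eta-q)\Big]dx=\mathbf E\int\psi\,\bar z(x)\,E_{R_x}\Big[\int\varphi\,e^{-W}dq\Big]dx .$$
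Hence $R_x$ is Gibbs with activity $\hat z=\mathbf E[\bar z(x)\mid t,\rho,R]$.

By Lemma 3.1, $\hat z$ has property 1. In particular, where $\rho(x)<\rho_*$, we have $\hat z=\varrho^{-1}(\rho(x))$ and $R_x=\mu_{\hat z}$. Set $z=\mathbf E[\bar z\mid t,\rho]$. Property 1 and the first part of property 3 follow. Property 2 follows from convexity and lower semicontinuity.

Finally, for a vector-valued cylinder function $\psi(t,\pi,x)$, (4.4) gives
$$L^{-d}E\sum_i\psi\cdot(\omega^L_i-\nabla V)\,e^{W(r_i,\eta-q_i)}=E\int\psi\cdot\nabla\bar z_L\,dx=-E\int\bar z_L\operatorname{div}\psi\,dx .$$
Here $\psi$ is again evaluated without the distinguished particle. Integrate in time and let $L\to\infty$. The $(t,\rho,x)$-marginal of $(\omega-\nabla V)e^W\mathsf C$ then has density $\nabla z$. On the fluid set, this density is $z(\xi(X)-\nabla V)$. ∎

### 4.3. Identification of the current

Let $-j$ be the density of the $(t,\rho,x)$-marginal of $J\mathsf C$. Then $|j|^2/\rho$ is integrable, $j=0$ where $\rho=0$, and (4.3) becomes
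$$\mathbf E\Psi(\rho_t)-\Psi(\rho_0)=\int_0^t\mathbf E\int\nabla\frac{\delta\Psi}{\delta\rho}\cdot j\,dx\,ds .\tag{4.5}$$

**Lemma 4.2.** *On the fluid set, $j=-M(\rho)\nabla(\log z+V)$. For every $t\le T$,*
$$\mathbf E\mathcal F[\rho_t]+\int_0^t\mathbf E\int_{\{0<\rho<\rho_*\}}M(\rho)\,|\nabla(\log z+V)|^2\,dx\,ds\le\mathcal F[\rho_0].\tag{4.6}$$

*Proof.* Let $\psi(t,\pi,x)$ be a cylinder function, compactly supported in $0<t<T$. For a polynomial $g$, we can move $g(\Gamma)$ onto a test field and commute it with $\psi$, with an error $O(1/L)$. On the fluid set, the weak limit of $g(\Gamma)X^L$ is therefore $g(\Gamma)X$. By uniform approximation on $[C_0^{-1},C_0]$, this holds for every continuous $g$. In particular, $J=(\mathcal AX)^r$ there.

To see that $X$ is closed, insert into the sum in (3.2) the factor
$$\psi\big(t,\pi^L(\eta^{ij}),y/L\big)\,e^{V(r_i/L)+V(r_j/L)-2V(y/L)} .$$
The resulting vector field $Y^L$ satisfies $\nabla^*Y^L=0$ exactly. Hence $E[X^L\cdot Y^L]=L\int\nabla f\cdot Y^Ld\nu_L=0$. Since $Y_i^L=\psi(t,\pi^L,r_i/L)Y_i+O(1/L)$, we obtain $\int\psi\,X\cdot Y\,d\mathsf C=0$. Thus $X$ is closed almost everywhere on the fluid set.

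Next, let $F$ be a test function, and test (2.1) with
$$G=L^{-d-1}\int_{L\mathbb T}\psi(t,\pi^L,y/L)\,F(\tau_y\eta)\,dy .$$
Both $G$ and $\partial_tG$ are $O(1/L)$, whereas $L\nabla_iG=L^{-d}\big(\psi\,(\nabla^\sharp F)_i+O(1/L)\big)$. In the limit, $\langle\mathcal AX,\nabla^\sharp F\rangle=0$ almost everywhere on the fluid set. Countably many $F$ generate all the spaces $\mathcal P_z$, so $\mathcal AX\perp\mathcal P_z$.

By Proposition 3.3 and Lemma 4.1, $X$ is a corrector for $\xi=\nabla(\log z+V)$. The first identity in (2.4) gives the formula for $j$.

The dissipation in (4.1) is the squared norm of $\gamma\Gamma^{1/2}\Phi^L$, or of $(\Gamma^{-1/2}\omega^L,\Phi^L)$ if $\gamma=\infty$. Lower semicontinuity, the second identity in (2.4) and Lemma 3.1(4) give (4.6). ∎

### 4.4. Proof of Theorem 2.1

The current has not been identified where $\rho\ge\rho_*$. We show that this region is null, using a chain rule that only involves lower densities.

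**Lemma 4.3.** *Let $g(x,\rho)$ be Lipschitz and vanish for $\rho\ge\rho_1$, where $\rho_1<\rho_*$. If $\partial_\rho B=g$, then*
$$\mathbf E\int B(x,\rho_t)\,dx-\int B(x,\rho_0)\,dx=\int_0^t\mathbf E\int j\cdot\nabla[g(x,\rho)]\,dx\,ds .$$

*Proof.* See Appendix A.2. ∎

Let $\vartheta(x,\rho)=\mathfrak f'(\rho)+V(x)-s_0$, which has the sign of $\rho-\rho^+(x)$. Define
$$B_-(x,\rho)=\int_{\rho^+(x)}^\rho\min(\vartheta,0),\qquad B_+(x,\rho)=\int_{\rho^+(x)}^\rho\max(\vartheta,0).$$
The mass is conserved, so $\mathcal F$ and $\int(B_-+B_+)\,dx$ differ by a constant.

Apply Lemma 4.3 to $g=\max(\min(\vartheta,0),-n)$ and let $n\to\infty$. Lemma 4.2 and monotone convergence give
$$\mathbf E\int B_-(x,\rho_t)\,dx+\int_0^t\mathbf E\int_{\{0<\rho<\rho^+\}}M\,|\nabla(\log z+V)|^2\,dx\,ds=\int B_-(x,\rho_0)\,dx .$$
Subtracting this from (4.6), we find
$$\mathbf E\int B_+(x,\rho_t)\,dx\le\int B_+(x,\rho_0)\,dx=0 .$$
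Thus $\rho_t\le\rho^+$ almost surely. Consequently,
$$\int_0^T\mathbf E\|\nabla\rho\|_{L^2}^2\,dt<\infty,\qquad j=-\nabla K(\rho)-M(\rho)\nabla V\quad\text{almost everywhere}.\tag{4.7}$$

**Lemma 4.4.** *Let $(Q_t)$ and $(\tilde Q_t)$ be laws of densities with values in a compact subset of $[0,\rho_*)$. Suppose that both satisfy (4.5) and (4.7) with the same $\rho_0$. Then $Q_t=\tilde Q_t$, and this law is a point mass.*

*Proof.* See Appendix A.3. ∎

Taking $\tilde Q=Q$ gives $Q_t=\delta_{\rho_t}$. By (4.5) and (4.7), $\rho$ is a weak solution. Every weak solution defines a family $\tilde Q$ as in the lemma, so $\rho$ is unique and the whole sequence converges. This proves Theorem 2.1. ∎

## 5. Comparison with the existing theories

Let $g$ be the equilibrium pair distribution function. For a slowly varying density, the integral equation for the current in [4] gives the mobility
$$\Big(1+\rho\int g(r)\,e\cdot(Z_1+Z_2)(r)\,e\,dr\Big)^{-1}.$$
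This is $m_-$ written out for a pairwise additive friction tensor. In the same way, the mobility of [3] is $m_+$ written out for a pairwise additive diffusion tensor.

Formula (2.6) is the variational form of the Green–Kubo formula [22]. The difference $m_+-m_\infty$ corresponds to the memory contribution studied in [23].

*Proof of Theorem 2.2.* A bar denotes the average over all momenta. If $Y\in\mathcal P_z$, then $(\bar Y^r,0)\in\mathcal P_z$, as one sees by averaging the test functions. By stationarity, $\langle Y^r\rangle=0$.

Let $h$ be a smooth bounded local field of the positions with bounded derivatives. Apply Step 1 of Proposition 3.3 to $F=\sum_i\varphi(r_i)\,p_i\cdot h_i$, where $\varphi\in C_c^\infty$ and $\int\varphi=1$. This produces $Y\in\mathcal P_z$ with $Y^p=h$. In particular, $(0,e)\in\mathcal P_z$. By density,
$$\langle H,Y^p\rangle=0\ \text{ for all }Y\in\mathcal P_z\quad\Longrightarrow\quad\bar H=0 .\tag{5.1}$$

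For $\gamma<\infty$, let $(\omega_\gamma,-J_\gamma/\gamma)$ be the corrector for $e$ from Lemma 3.4. Then
$$\langle J_\gamma,Y^r\rangle+\gamma\langle\omega_\gamma-\Gamma J_\gamma,Y^p\rangle=0\qquad(Y\in\mathcal P_z),\tag{5.2}$$
and $\langle J_\gamma\rangle=m_\gamma e$, $\langle J_\gamma,\Gamma J_\gamma\rangle=m_\gamma$.

*Part 1.* For $\gamma=\infty$, the corrector minimizes $\langle X,\mathcal AX\rangle$ over $(e,0)+\mathcal P_z$. Replacing $X$ by $(\bar\omega,0)$ does not increase this quantity. The minimizer therefore has the form $(\omega_\infty,0)$, and (2.6) follows. Taking $F=0$ gives $m_\infty\le m_+$.

Testing (5.2) with $(0,e)$ gives $\langle\Gamma J_\gamma,e\rangle=1$. By Cauchy–Schwarz, $m_\gamma\ge m_-$, with equality only if $J_\gamma$ is constant. Testing with $(\omega_\infty-e,0)$ gives
$$m_\gamma=\langle J_\gamma,\omega_\infty\rangle\le(m_\gamma m_\infty)^{1/2}.$$
For monotonicity, test (5.2) at $\gamma$ with the corrector at $\gamma'$ minus $(e,0)$, and divide by $\gamma$. Add the identity with $\gamma$ and $\gamma'$ exchanged. The terms containing $\omega$ cancel, leaving
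$$\frac{m_\gamma}\gamma+\frac{m_{\gamma'}}{\gamma'}=\Big(\frac1\gamma+\frac1{\gamma'}\Big)\langle J_\gamma,\Gamma J_{\gamma'}\rangle\le\Big(\frac1\gamma+\frac1{\gamma'}\Big)\frac{m_\gamma+m_{\gamma'}}2 .$$
Hence $(m_\gamma-m_{\gamma'})(\gamma-\gamma')\ge0$.

*Part 2.* Let $m=\lim_{\gamma\to\infty}m_\gamma$. By Lemma 3.4, along a subsequence $\omega_\gamma\rightharpoonup\omega$ and $J_\gamma\rightharpoonup J$, with $(\omega-e,0)\in\mathcal P_z$. Dividing (5.2) by $\gamma$ and using (5.1), we get $\bar\omega=\Gamma\bar J$. Testing (5.2) with $(\bar\omega-e,0)$ and passing to the limit gives
$$m=\langle J,\bar\omega\rangle=\langle\bar\omega,\Gamma^{-1}\bar\omega\rangle\ge m_\infty .$$
Thus $m=m_\infty$.

By Dini's theorem, $M$ and $K$ converge locally uniformly on $[0,\rho_*)$. The solutions are bounded by $\rho^+$ and are bounded in $L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$. The Aubin–Lions lemma and uniqueness give their convergence.

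*Part 3.* Let $m=\lim_{\gamma\to0}m_\gamma$, and let $J$ be a weak limit of $J_\gamma$. By Lemma 3.4, $\gamma\omega_\gamma\to0$. Hence $(0,-J)$ is closed, which implies $\nabla_rJ(q,\eta)=0$. The average $\bar J$ is then a translation invariant function of $\eta$. By ergodicity, $\bar J=me$. Therefore
$$m\ge\langle J,\Gamma J\rangle\ge\langle\bar J,\Gamma\bar J\rangle=m^2/m_- ,$$
and Part 1 gives $m=m_-$.

*Part 4.* Suppose that $m_\gamma=m_-$. By monotonicity we may take $\gamma<\infty$. Then $J_\gamma=m_\gamma e$, and (5.2) and (5.1) give $\bar\omega_\gamma=m_\gamma\Gamma e$. Thus $(\Gamma e,0)$ is closed.

Every ball is empty with positive probability, so we may test closedness on an isolated pair. There, $\Gamma e$ equals $e+v(r_1-r_2)$ at both particles, where $v=(Z_1+Z_2)e$. Closedness in $r_1$ makes $\nabla v$ symmetric. Closedness in $(r_1,r_2)$ makes it antisymmetric. So $v$ is constant, and hence zero. By isotropy, $Z_1+Z_2\equiv0$.

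For the second statement, $\mu_z$ is Poisson and $\Gamma^{-1}$ is diagonal, with scalar entries $D_i$. If $m_\infty=m_+$, then $F=0$ is a minimizer in (2.6). Hence $E\sum_iD_i\,e\cdot\nabla_iF=0$ for all test functions $F$ of the positions.

Take $F=F_1F_2$, where $F_1$ has mean zero and depends on the interior of a ball $B$, and $F_2$ depends on its exterior. Integration by parts and independence give $E[F_1F_2H]=0$, where
$$H=\sum_{\operatorname{dist}(r_i,B)<1}e\cdot\nabla_iD_i .$$
Thus $H$ does not depend on the configuration inside $B$. Take the surroundings of $B$ to be empty and compare with the empty interior. By continuity, $\sum_ie\cdot\nabla_iD_i=0$ for every finite configuration.

For three particles with $r_2=r_3=r_1-r$, this sum equals
$$-2\,e\cdot\nabla Z_1(r)\,\Big[(1+2Z_1(r))^{-2}-(1+Z_1(r)+Z_1(0))^{-2}\Big].$$
It is nonzero wherever $e\cdot\nabla Z_1(r)\ne0$ and $Z_1(r)\neq Z_1(0)$. Such points exist, which is a contradiction. ∎

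## 6. Conclusions and open problems

On the macroscopic scale, the Kramers and Smoluchowski dynamics lead to the same overdamped equation. The disagreement found in [4] therefore comes from the closures, which bound the true mobility from opposite sides.

The proof shows where the Enskog closure fails. It assigns to a particle a mean velocity that does not depend on the positions of its neighbours. The true mean velocity is proportional to $\bar J_\gamma$, and its dependence on the neighbours is of the same order as the current. Without potential forces, this dependence disappears at low friction, when a particle samples many environments before its velocity relaxes.

Several restrictions remain. The interactions must be bounded, so hard cores, lubrication singularities and pair interactions without saturation are not covered. Removing saturation would require weighted versions of Lemma 3.2, Proposition 3.3 and Lemma 4.1. The friction has finite range, which excludes the Oseen interaction of an unbounded solvent. When $U\ne0$, the activity must stay below $z_*$, and we do not know the correct equation across a phase transition. Finally, the argument rests on compactness and gives no rate of convergence.

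## Appendix A. Proofs of the auxiliary lemmas

### A.1. Proof of Lemma 3.1

Parts 1 and 3 are standard coupling arguments of Dobrushin type; see also [24].

*Part 1.* In a cube $\Lambda$ with fixed exterior, let particles die at rate one and be born at rate $\lambda\,dq$. This process is reversible for the conditional Gibbs law. Couple two copies so that common particles die together and births agree as often as possible.

Each discrepancy disappears at rate one. By telescoping $\lambda$, it creates new discrepancies at total rate at most $z\alpha<1/4$, all within distance one. If the exteriors agree, the expected number of discrepancies therefore decays at rate at least $3/4$. The variance of the semigroup applied to a bounded function is then $O(e^{-3t/2})$. The spectral theorem gives the Poincaré inequality in $\Lambda$.

If the exteriors differ, weight each discrepancy by $e^{-|r|}$. The expected total weight decays at rate at least $1-\exp(1)/4>0$, apart from a source near $\partial\Lambda$. This source vanishes as $\Lambda\uparrow\mathbb R^d$. The finite-volume laws thus converge locally, uniformly in the exterior. This gives existence, uniqueness and the Poincaré inequality in infinite volume.

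Uniqueness implies the symmetries of $\mu_z$ and its tail triviality, and hence ergodicity. It also implies continuity in $z$, since (2.2) is stable under weak limits.

*Part 2.* Work in a cube with empty exterior, and let $n$ be the particle number. Part 1 gives $\operatorname{Var}n\le\frac43En$. For $I=n-\int\lambda\,dq$, identity (2.2) gives $\operatorname{Cov}(n,I)=En$ and $\operatorname{Var}I\le(1+z\alpha)En$. Hence $\operatorname{Var}n\ge\frac45En$, and
$$\frac{d\log En}{d\log z}=\frac{\operatorname{Var}n}{En}\in\Big[\frac45,\frac43\Big].$$
In the limit, $\Pi'(\log z)=\varrho(z)$, and the claims about $\mathfrak f$ follow.

Since $W(r,\emptyset)=0$, telescoping gives
$$\Big|\int_\Lambda e^{-W(r,\eta)}dr-|\Lambda|\Big|\le\alpha n',\tag{A.1}$$
where $n'$ counts the particles within distance one of $\Lambda$. Thus $\varrho\le z(1+\alpha\varrho)$, and so $3\alpha\varrho<1$.

Because $W$ is bounded, forbidding particles in a region of volume $v$ changes a log partition function by $O(v)$. Emptying corridors of unit width factorizes the partition function. This shows that $\Pi$ exists and does not depend on the exterior. By Jensen's inequality, the density of a stationary Gibbs law of activity $e^s$ is a subgradient of $\Pi$ at $s$. Convexity of $\Pi$ gives the last claim.

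*Part 3.* Resample each of the $n$ labelled particles at rate one from its conditional law. By (A.1), moving one particle changes the conditional law of another by at most $2\alpha/(|\Lambda|-\alpha n')$ in total variation. Under the optimal coupling, the expected number of discrepancies decays at rate at least
$$1-\frac{2\alpha\rho_1}{1-\alpha\rho_1}>0 .$$
The spectral gap follows as in Part 1.

*Part 4.* Let $s\in C(\mathbb T)$. The corridor argument shows that the log partition function with activity $e^{s(r/L)}$ is $L^d\int\Pi(s)\,dx+o(L^d)$. For finitely many such functions $s_k$, the Gibbs variational inequality gives
$$\mathcal E_L\ge E\max_k\Big(\int(s_k+V)\,d\pi^L-\int\Pi(s_k)\,dx\Big)-o(1).$$
Let $L\to\infty$, and then let the $s_k$ exhaust a dense set. Since $\Pi(s)\le e^{s+C_0}$, $\mathfrak f$ is superlinear, and the supremum is $\mathcal F[\pi]$. ∎

### A.2. Proof of Lemma 4.3

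Choose $\rho_1<\rho_2<\rho_3<\rho_*$. Put $s=\sqrt z$ and $s_k=\sqrt{\varrho^{-1}(\rho_k)}$. By Lemma 4.1, $\min(\rho,\rho_3)$ is a Lipschitz function of $s$, so its gradient is square-integrable. The current $j$ is square-integrable on $\{\rho\le\rho_3\}$. By approximation, we may therefore assume that $g$ is smooth.

Let $\delta_\varepsilon$ be the probability density on $\mathbb R^d$ proportional to $\exp(-\sqrt{1+|x/\varepsilon|^2})$. It satisfies $|\nabla\delta_\varepsilon|\le\delta_\varepsilon/\varepsilon$ and a Poincaré inequality with constant $C\varepsilon^2$. A subscript $\varepsilon$ denotes convolution with it.

The functional $\int B(x,\rho_\varepsilon)\,dx$ can be approximated by Riemann sums, so (4.5) applies to it. The integrand on the right is $j_\varepsilon\cdot\nabla[g(x,\rho_\varepsilon)]$, which is supported on $A_\varepsilon=\{\rho_\varepsilon\le\rho_1\}$. On this set,
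$$|j_\varepsilon|^2\le\rho_1\,(|j|^2/\rho)_\varepsilon ,$$
and the right side is uniformly integrable. Let $h=(\rho-\rho_3)_+$. By Vitali's theorem, it remains to prove that $1_{A_\varepsilon}\nabla h_\varepsilon\to0$ in $L^2$.

For $x\in A_\varepsilon$, Markov's inequality shows that $\{s\le s_2\}$ has mass at least $1-\rho_1/\rho_2$ under $\delta_\varepsilon(x-\cdot)$. By Lemma 4.1(1), $h\le C(s-s_2)_+^2$. The Poincaré inequality therefore gives $h_\varepsilon\le C\varepsilon^2(|\nabla s|^2)_\varepsilon$ on $A_\varepsilon$. Hence
$$1_{A_\varepsilon}|\nabla h_\varepsilon|^2\le1_{A_\varepsilon}\varepsilon^{-2}h_\varepsilon^2\le C\,1_{A_\varepsilon}h_\varepsilon\,(|\nabla s|^2)_\varepsilon .$$
The factor $1_{A_\varepsilon}h_\varepsilon$ is bounded and tends to zero almost everywhere. The last factor converges in $L^1$. The product thus tends to zero in $L^1$. ∎

### A.3. Proof of Lemma 4.4

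Put $w=K(\rho)$. Since $j$ and $\nabla\rho$ are square-integrable, mollifying in (4.5) gives
$$\iint\mathbf E\,B(\rho)\,\partial_t\phi\,dx\,dt=\iint\mathbf E\,(\nabla w+M\nabla V)\cdot\nabla\big(B'(\rho)\phi\big)\,dx\,dt\tag{A.2}$$
for Lipschitz $B'$ and smooth $\phi$ compactly supported in $0<t<T$. The same mollification shows that $\mathbf E\|\rho_t\|_{L^2}^2$ is continuous on $[0,T]$. Together with weak continuity, this makes $Q_t$ continuous as a law on $L^2$.

Let $\rho$ and $\tilde\rho$ be independent, with laws $Q_t$ and $\tilde Q_s$. Then $D(t,s)=\mathbf E\|\rho-\tilde\rho\|_{L^1}$ is continuous and $D(0,0)=0$. Quantities with a tilde are evaluated at $(s,y)$, and the others at $(t,x)$.

Take $\phi=a(t,s)\delta_\varepsilon(x-y)$, where $a\ge0$ is smooth with compact support and $\delta_\varepsilon$ is now a compactly supported mollifier. Let $S$ be a smooth, odd, nondecreasing approximation of the sign function. Use (A.2) with
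$$B(\rho)=\int_{\tilde\rho}^\rho S(K(v)-\tilde w)\,dv,$$
and use the symmetric identity for $\tilde\rho$. Add the two and integrate over all variables. As $S\to\operatorname{sgn}$, the left side tends to $\mathbf E\int|\rho-\tilde\rho|(\partial_t+\partial_s)\phi$.

On the right side, use $\nabla_y\phi=-\nabla_x\phi$ and integrate by parts. The diffusion terms combine to
$$\mathbf E\int S'(w-\tilde w)\,|\nabla w-\nabla\tilde w|^2\phi\ \ge0 .$$
In the drift terms, write
$$M\,S'(w-\tilde w)\nabla w=\nabla_x\int_{\tilde w}^wS'(v-\tilde w)\,M(K^{-1}v)\,dv .$$
By continuity of $M$, this integral tends boundedly to $\operatorname{sgn}(\rho-\tilde\rho)\tilde M$. Treat the symmetric term in the same way and integrate by parts. The drift terms then converge to
$$\mathbf E\int H(\rho,\tilde\rho)\,\operatorname{div}_x\big[(\nabla V(x)-\nabla V(y))\phi\big]+O(\varepsilon),$$
where $H=\operatorname{sgn}(\rho-\tilde\rho)(M-\tilde M)$ is a continuous function of $(\rho,\tilde\rho)$.

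The divergence is $O(\varepsilon^{-d})$, is supported in $|x-y|\le C\varepsilon$, and has zero integral in $x$. We may thus subtract $H(\rho(y),\tilde\rho(y))$ from $H$. By continuity of translations in $L^1$, the expression tends to zero with $\varepsilon$.

We conclude that $\iint D\,(\partial_t+\partial_s)a\ge0$ for all $a\ge0$. Hence $D(t,t)$ is nonincreasing, and so it vanishes. Independent samples from $Q_t$ and $\tilde Q_t$ therefore agree almost surely, which proves the lemma. ∎
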